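# The circle transfer and the image of the telescope map

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every prime and every height $n\ge1$, we prove that a homotopy class in the cyclotomic completion of a telescope lifts to the telescope whenever it is a circle transfer. In particular, $\alpha_1\zeta_n$ generates $v_n$-periodic families in finite complexes. This is the case $d=1$ of a theorem about $\mathbb Z_p^d$-towers of spectra: $d$-fold circle transfers of $p$-power torsion classes always lift along the hyperdescent map. We show that this theorem is optimal at every height.

## 1. Introduction

Periodic families in stable homotopy theory are defined in one category and computed in another. If $F$ is a finite $p$-local spectrum of type $n\geq 1$ with a $v_n$-self map $v$, the two are compared by the *telescope map*
$$v^{-1}\pi_*F\longrightarrow \pi_*L_{K(n)}F .$$
The target can be approached through the cohomology of the Morava stabilizer group. A class found there yields a periodic family in $\pi_*F$ precisely when it lies in the image.

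Ravenel conjectured that this map is an isomorphism [Rav], and at height one this was proved by Mahowald and Miller [Mah, Mil]. Mahowald, Ravenel and Shick described how it should fail at larger heights [MRS]. Burklund, Hahn, Levy and Schlank proved that it fails for every $n\ge2$, and computed a height two example in algebraic $K$-theory where the corresponding map is not surjective [BHLS].

This leaves open the *lifting problem*: which classes come from the telescope? The positive results known to us, such as [BMQ, CD], construct particular height two families and then detect them. We give a criterion which holds at all heights and primes, and which refers only to the target.

### 1.1. Cyclotomic completion

The telescope map factors through the cyclotomic completion of [BCSY]:
$$v^{-1}F\longrightarrow (v^{-1}F)^{\wedge}_{\mathrm{cyc}}\longrightarrow L_{K(n)}F .$$
It is the first of these maps which is shown in [BHLS] not to be an equivalence.

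Call a spectrum *telescopic of height $n$* if it has the form $F\otimes Z$, with $F$ finite of type $n$ and $Z$ an $L_n^f$-local spectrum. The basic example is $v^{-1}F$. Let
$$t\colon T=\Sigma\mathbb{CP}^\infty_+\longrightarrow \mathbb S$$
be the circle transfer. A class in $\pi_*X$ is a *$d$-fold circle transfer* if it is in the image of $t^{\otimes d}\colon\pi_*(T^{\otimes d}\otimes X)\to\pi_*X$. When $d=1$ we call it a *circle transfer*.

**Theorem A.** *Let $M$ be telescopic of height $n\ge1$. Every circle transfer in $\pi_*M^{\wedge}_{\mathrm{cyc}}$ is in the image of $\pi_*M$. In particular, the cokernel of $\pi_*M\to\pi_*M^{\wedge}_{\mathrm{cyc}}$ is annihilated by every circle transfer in $\pi_*\mathbb S$, including $\eta$ for $p=2$ and $\alpha_1$ for $p$ odd.*

The cyclotomic extension defines a class $\zeta_n\in\pi_{-1}L_{K(n)}\mathbb S$, as in the work of Devinatz and Hopkins [DH]. Its construction uses infinite Galois descent, so it provides no lift to the telescope. Many of its multiples lift nonetheless.

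**Corollary B.** *Let $F$ be finite of type $n\geq1$, let $y\in\pi_*F$, and let $u\in\pi_*\mathbb S$ be a circle transfer. For all $s\gg0$, the class $v^s u\zeta_n y\in\pi_*L_{K(n)}F$ is in the image of $\pi_*F$.*

*Suppose that $p$ is odd, $n\ge2$, $p\nmid n$, and $y$ is the bottom cell of a generalized Moore spectrum. Then the classes $v^s\alpha_1\zeta_ny$ are all nonzero.*

These results fall short of a full solution of the lifting problem in two ways. Theorem A is a sufficient condition and does not describe the whole image. It also says nothing about the map from the cyclotomic completion to the $K(n)$-localization. What we determine completely is which multiples of the fundamental class lift for reasons of $\mathbb Z_p^d$-descent alone.

### 1.2. Galois towers

Write $\Gamma_k=(\mathbb Z/p^k)^d$. A *$\mathbb Z_p^d$-tower* consists of spectra $X_k$ with $\Gamma_k$-actions, for $k\geq0$, and $\Gamma_{k+1}$-equivariant maps $X_k\to X_{k+1}$ inducing equivalences
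$$X_k\simeq X_{k+1}^{\,h\ker(\Gamma_{k+1}\to\Gamma_k)}.$$
Its *hyperdescent map* is
$$X_0\longrightarrow\widehat X:=(\operatorname{colim}_kX_k)^{h\mathbb Z^d}.$$
The question of when this is an equivalence is studied by Clausen and Mathew [CM]. The next theorem requires no hypothesis on the tower.

**Theorem C.** *Let $X$ be a $\mathbb Z_p^d$-tower, and let $z\in\pi_*(T^{\otimes d}\otimes\widehat X)$ be annihilated by a power of $p$. Then $t^{\otimes d}(z)$ is in the image of $\pi_*X_0\to\pi_*\widehat X$.*

The circle transfer cannot be replaced by anything larger. For a spectrum $M$ and $y\in\pi_jM$, let $\omega y\in\pi_{j-d}M^{B\mathbb Z^d}$ be the class obtained by collapsing the torus $B\mathbb Z^d$ onto its top cell.

**Theorem D.** *Let $M$ be telescopic of height $n\ge1$. There is a $\mathbb Z_p^d$-tower $X$ of telescopic spectra of height $n$ with $\widehat X\simeq M^{B\mathbb Z^d}$, for which $\omega y$ lifts to $X_0$ if and only if $y$ is a $d$-fold circle transfer.*

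### 1.3. The proof

Take $d=1$. Any class in $\widehat X$ comes from some $X_k^{h\mathbb Z}$, where a subgroup of finite index acts trivially. To lift it, it suffices to extend it from $B\mathbb Z$ to $B\mathbb Z/p^l$ for some $l\ge k$.

Increasing $l$ multiplies the obstruction by a power map $\psi$ between representation spheres. Modulo a power of $p$, the map $\psi$ becomes divisible by any prescribed power of an Euler class. This extends the class over any given skeleton. It does not deal with all skeleta at once, and this is how hyperdescent can fail.

After multiplication by a circle transfer, the $N$th power of the Euler class becomes divisible by the $(N+1)$st. The single extra factor kills the entire obstruction. This step resembles the Kahn–Priddy theorem [KP], in that it uses the vanishing of transfers on the bottom cell of a stunted projective spectrum.

### 1.4. Contents

In Section 2 we prove the required factorization of $\mathbb T$-equivariant maps. In Section 3 we deduce Theorem C, and in Section 4 we prove Theorem D. Section 5 contains the applications to telescopes and to algebraic $K$-theory.

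### Notations and conventions

1. All spectra are $p$-local, and we suppress $\Sigma^\infty$. The dual of $X$ is $X^\vee$.
2. A $G$-spectrum is an object of $\mathrm{Fun}(BG,\mathrm{Sp})$, and $\mathrm{map}_G$ is the mapping spectrum in this category. An unspecified action is trivial.
3. We write $\mathbb T$ for the circle group, $\lambda$ for its standard character, and $\lambda^q$ for the character of weight $q$.
4. For a representation $V$ we use the cofiber sequence
$$S(V)_+\xrightarrow{\,c\,}\mathbb S\xrightarrow{a_V}S^V\xrightarrow{\delta_V}\Sigma S(V)_+ .$$
5. The map $z\mapsto z^q$ gives $\mathbb T$-maps $\pi_q\colon S(\lambda)_+\to S(\lambda^q)_+$ and $\psi_q\colon S^\lambda\to S^{\lambda^q}$. They satisfy
$$\psi_q\circ a_\lambda=a_{\lambda^q},\qquad \Sigma\pi_q\circ\delta_\lambda=\delta_{\lambda^q}\circ\psi_q .$$

## 2. The circle transfer and power maps

In this section we show that, for large $q$ and with torsion coefficients, the product of $\pi_q$ with the circle transfer factors through $c$. We first prove the two divisibility statements described in §1.3.

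**Recollection 2.1.** For $0\le N\le\infty$, let
$$\mathbb{CP}^{N-1}_{-1}=\big(S^{-\lambda}\otimes S((N+1)\lambda)_+\big)_{h\mathbb T}$$
be the Thom spectrum of $-\lambda$ over $\mathbb{CP}^N$. The case $N=0$ is its bottom cell $\mathbb S^{-2}$, and the quotient by this cell is $\mathbb{CP}^{N-1}_+$. We obtain compatible cofiber sequences
$$T_N:=\Sigma\mathbb{CP}^{N-1}_+\xrightarrow{\,t_N\,}\mathbb S\xrightarrow{\,b\,}\Sigma^2\mathbb{CP}^{N-1}_{-1}.\tag{2.1}$$
Knapp identified $t=t_\infty$ with the circle transfer [Kn], and we use only the description (2.1).

The operation $Sq^2$, or $P^1$ at odd primes, is nonzero on the Thom class of $-\lambda$. Thus $b$ kills $\eta$, respectively $\alpha_1$, and these classes are circle transfers. In particular, $\pi_{-1}\mathbb{CP}^\infty_{-1}=0$.

We also use the natural norm maps $\Sigma X_{h\mathbb T}\to X^{h\mathbb T}$ and, for finite $G$, $X_{hG}\to X^{hG}$. They are equivalences when $X$ is built from finitely many free cells.

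Fix a finite $N\ge1$, and let $j\colon S^\lambda\to S^{(N+1)\lambda}$ be induced by the inclusion of the first summand. Note that $j\circ a_\lambda=a_{(N+1)\lambda}$.

**Lemma 2.2.** *There is a $\mathbb T$-map $t'\colon S^\lambda\to T_N^\vee$ such that*
$$t_N^\vee\otimes j\simeq\big(T_N^\vee\otimes (j\circ a_\lambda)\big)\circ t'\colon\ S^\lambda\longrightarrow T_N^\vee\otimes S^{(N+1)\lambda}.$$

*Proof.* Write $\delta=\delta_{(N+1)\lambda}$. We must show that $t_N^\vee\otimes(\delta\circ j)$ is null. By adjunction, this map corresponds to the composite
$$T_N\xrightarrow{\,t_N\,}\mathbb S\xrightarrow{\,\epsilon\,}\big(S^{-\lambda}\otimes\Sigma S((N+1)\lambda)_+\big)^{h\mathbb T}\simeq\Sigma^2\mathbb{CP}^{N-1}_{-1}.$$
Here $\epsilon$ is adjoint to $\delta\circ j$, and the equivalence is given by the norm.

The map $\delta\circ j$ factors through $\Sigma S(\lambda)_+$. By naturality of the norm, $\epsilon$ therefore factors through the bottom cell. It is thus a multiple of $b$, and $b\circ t_N$ is null. ∎

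**Lemma 2.3.** *Let $W$ be a spectrum with $p^e\cdot\mathrm{id}_W=0$, and let $q=p^{eN}$. There is a $\mathbb T$-map*
$$g\colon W\otimes S^{(N+1)\lambda}\to W\otimes S^{\lambda^q}\qquad\text{with}\qquad g\circ(W\otimes j)\simeq W\otimes\psi_q .$$

*Proof.* Put $q_r=p^{er}$. We construct extensions
$$g_r\colon W\otimes S^{(r+1)\lambda}\to W\otimes S^{\lambda^{q_r}}$$
of $W\otimes\psi_{q_r}$ by induction, starting with $g_0=\mathrm{id}$.

Let $g_r'$ be the composite of $g_r$ with the map induced by the $p^e$th power map $S^{\lambda^{q_r}}\to S^{\lambda^{q_{r+1}}}$. This power map has degree $p^e$, so $g_r'$ is nonequivariantly null. Now consider the cofiber sequence
$$W\otimes S^{(r+1)\lambda}\otimes S(\lambda)_+\longrightarrow W\otimes S^{(r+1)\lambda}\longrightarrow W\otimes S^{(r+2)\lambda}.$$
Since $S(\lambda)=\mathbb T$, equivariant maps out of the first term are the same as nonequivariant maps out of $W\otimes S^{(r+1)\lambda}$. The restriction of $g_r'$ to the first term is therefore equivariantly null. We take $g_{r+1}$ to be any extension of $g'_r$, and set $g=g_N$. ∎

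**Proposition 2.4.** *Let $W$ and $q$ be as in Lemma 2.3. For each $d\ge1$, the $\mathbb T^d$-map*
$$W\otimes(t_N^\vee\otimes\pi_q)^{\otimes d}\colon\ W\otimes S(\lambda)_+^{\otimes d}\longrightarrow W\otimes\big(T_N^\vee\otimes S(\lambda^q)_+\big)^{\otimes d}$$
*factors through $W\otimes c^{\otimes d}\colon W\otimes S(\lambda)^{\otimes d}_+\to W$.*

*Proof.* Suppose first that $d=1$. It suffices to show that the suspension of our map is null after precomposition with $W\otimes\delta_\lambda$. That composite is $W\otimes t_N^\vee\otimes(\delta_{\lambda^q}\circ\psi_q)$.

Using Lemma 2.3, then Lemma 2.2, and then Lemma 2.3 again, we have
$$\begin{aligned}
W\otimes t_N^\vee\otimes\psi_q
&\simeq(T_N^\vee\otimes g)\circ(W\otimes t_N^\vee\otimes j)\\
&\simeq(T_N^\vee\otimes g)\circ\big(W\otimes T_N^\vee\otimes(j\circ a_\lambda)\big)\circ(W\otimes t')\\
&\simeq\big(W\otimes T_N^\vee\otimes(\psi_q\circ a_\lambda)\big)\circ(W\otimes t').
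\end{aligned}$$
Since $\psi_q\circ a_\lambda=a_{\lambda^q}$ and $\delta_{\lambda^q}\circ a_{\lambda^q}$ is null, this proves the case $d=1$. Write the resulting factorization as $h\circ(W\otimes c)$.

For general $d$, apply this factorization in one coordinate at a time. The map becomes $h_dc_d\cdots h_1c_1$, where $c_i$ involves only the $i$th coordinate, and $h_i$ involves only $W$ and the $i$th coordinate. For $i\ne i'$, the maps $c_i$ and $h_{i'}$ act on different tensor factors and hence commute. The composite is therefore $h_d\cdots h_1\circ(W\otimes c^{\otimes d})$. ∎

## 3. Lifting along the hyperdescent map

We now translate Proposition 2.4 into a statement about homotopy fixed points. Theorem C follows from it by compactness.

**Proposition 3.1.** *Let $Y$ be a $\Gamma_k$-spectrum, let $W$ be a finite spectrum with $p^e\cdot\mathrm{id}_W=0$, and let $l=k+eN$. Then*
$$t_N^{\otimes d}\colon\ T_N^{\otimes d}\otimes W\otimes Y^{h\mathbb Z^d}\longrightarrow W\otimes Y^{h\mathbb Z^d}$$
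*factors through the inflation map $W\otimes Y^{h\Gamma_l}\to W\otimes Y^{h\mathbb Z^d}$.*

*Proof.* Embed $\Gamma_l$ in $\mathbb T^d$ by sending the generator of each factor to $e^{2\pi i/p^l}$. Put $q=p^{eN}$, $A=S(\lambda)^d$ and $B=S(\lambda^q)^d$.

The group $\Gamma_l$ acts freely on $A$, and the map $A/\Gamma_l\to B\Gamma_l$ is $B\mathbb Z^d\to B\Gamma_l$. Thus
$$\mathrm{map}_{\Gamma_l}(A_+,Y)\simeq Y^{h\mathbb Z^d},$$
and $c^{\otimes d}\colon A_+\to\mathbb S$ induces the inflation map.

The power map $\pi\colon A\to B$ is the quotient by $\ker(\Gamma_l\to\Gamma_k)$. Consequently $\Gamma_k$ acts freely on $B$, and $A/\Gamma_l=B/\Gamma_k$. It follows that the composite
$$\mathrm{map}_{\Gamma_k}(B_+,Y)\longrightarrow\mathrm{map}_{\Gamma_l}(B_+,Y)\xrightarrow{\ \pi^*\ }\mathrm{map}_{\Gamma_l}(A_+,Y)$$
is an equivalence. In particular, $\pi^*$ has a section.

Apply Proposition 2.4 to $W^\vee$, restrict to $\Gamma_l$, and apply $\mathrm{map}_{\Gamma_l}(-,Y)$. Since $W$ and $T_N$ are finite, we find that
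$$t_N^{\otimes d}\otimes W\otimes\pi^*\colon\ T_N^{\otimes d}\otimes W\otimes\mathrm{map}_{\Gamma_l}(B_+,Y)\longrightarrow W\otimes Y^{h\mathbb Z^d}$$
factors through $W\otimes Y^{h\Gamma_l}$. Precomposing with the section of $\pi^*$ proves the proposition. ∎

*Proof of Theorem C.* Suppose that $p^az=0$, and let $W=\Sigma^{-1}\mathbb S/p^a$. The identity of $W$ is killed by $p^{2a}$, and $z$ lifts along $W\to\mathbb S$ to $\pi_*(T^{\otimes d}\otimes W\otimes\widehat X)$.

The torus $B\mathbb Z^d$ is a finite complex, so $\widehat X\simeq\operatorname{colim}_kX_k^{h\mathbb Z^d}$. We also have $T=\operatorname{colim}_NT_N$. The lift of $z$ therefore comes from $T_N^{\otimes d}\otimes W\otimes X_k^{h\mathbb Z^d}$ for some $N$ and $k$.

By Proposition 3.1, $t^{\otimes d}(z)$ comes from $X_k^{h\Gamma_l}$ for some $l\ge k$. The map $X_k^{h\Gamma_l}\to\widehat X$ factors through $X_l^{h\Gamma_l}\simeq X_0$, which finishes the proof. ∎

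## 4. Optimality

In this section we prove Theorem D using a tower of cochains on finite groups. Towers of this kind are a standard source of sheaves which are not hypercomplete; see [CM].

**Recollection 4.1.** Kuhn proved that $Z^{tG}$ is $T(n)$-acyclic whenever a finite group $G$ acts on a $T(n)$-local spectrum $Z$ [Ku].

Let $F$ be finite of type $n$ and let $Z$ be an $L_n^f$-local $G$-spectrum. Then $F\otimes Z\simeq F\otimes L_{T(n)}Z$. Its Tate construction is telescopic and $T(n)$-acyclic, and is therefore zero. Hence the norm
$$(F\otimes Z)_{hG}\longrightarrow(F\otimes Z)^{hG}$$
is an equivalence. In particular, $(F\otimes Z)^{hG}$ commutes with colimits in $Z$.

**Construction 4.2.** Let $M$ be telescopic of height $n$. For $l\ge k$, give $M$ the trivial $\Gamma_l$-action and set
$$X_{k,l}=M^{h\ker(\Gamma_l\to\Gamma_k)},\qquad X_k=\operatorname{colim}_lX_{k,l}.$$
These carry residual $\Gamma_k$-actions. The transition maps are inflation in $l$ and restriction in $k$. By Recollection 4.1, the $X_k$ form a $\mathbb Z_p^d$-tower.

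The pairs $(l,l)$ are cofinal, so $\operatorname{colim}_kX_k\simeq M$ with the trivial action. The hyperdescent map is the inflation map
$$\operatorname{colim}_lM^{B\Gamma_l}\longrightarrow M^{B\mathbb Z^d}.$$

To study it, fix $C=\mathbb Z/p^l\subset\mathbb T$ and let $D=(S(\lambda)_+^\vee)_{hC}$. The norm identifies $D$ with $\mathbb S^{B\mathbb Z}\simeq\mathbb S\oplus\mathbb S^{-1}$. Let
$$r=(r_0,r_1)\colon BC_+\longrightarrow\mathbb S\oplus\mathbb S^{-1}$$
be the map obtained from $c^\vee\colon\mathbb S\to S(\lambda)_+^\vee$ by taking homotopy orbits.

**Lemma 4.3.** *The map $\Sigma r_1\colon\Sigma BC_+\to\mathbb S$ factors through $t$.*

*Proof.* The dual of the cofiber sequence for $\lambda$ gives a cofiber sequence
$$BC_+\xrightarrow{\,r\,}D\longrightarrow\Sigma(S^{-\lambda})_{hC}.$$
Let $f\colon D\to\Sigma\mathbb{CP}^\infty_{-1}$ be the second map followed by $\Sigma(S^{-\lambda})_{hC}\to\Sigma(S^{-\lambda})_{h\mathbb T}$.

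Both maps in this composite are isomorphisms on $\pi_{-1}$. So $f$ restricts on $\mathbb S^{-1}$ to a unit multiple of the bottom cell. It is null on the summand $\mathbb S$, because $\pi_{-1}\mathbb{CP}^\infty_{-1}=0$.

Since $f\circ r$ is null, we conclude that $b\circ\Sigma r_1$ is null. The lemma now follows from (2.1). ∎

*Proof of Theorem D.* We use Construction 4.2. If $y$ is a $d$-fold circle transfer, then so is $\omega y$. A power of $p$ annihilates $M$, so Theorem C shows that $\omega y$ lifts.

Conversely, suppose that $\omega y$ comes from $M^{B\Gamma_l}$. Naturality of the norm, applied to $M\otimes(c^\vee)^{\otimes d}$, gives a commutative square
$$\begin{array}{ccc}
M\otimes(BC_+)^{\otimes d}&\xrightarrow{\ M\otimes r^{\otimes d}\ }&M\otimes D^{\otimes d}\\
\downarrow&&\downarrow\\
M^{B\Gamma_l}&\longrightarrow&M^{B\mathbb Z^d}.
\end{array}$$
The left map is an equivalence by Recollection 4.1. The right map is obtained by tensoring $M$ with the norm equivalence $D^{\otimes d}\simeq\mathbb S^{B\mathbb Z^d}$.

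This last equivalence preserves the bottom cell $\mathbb S^{-d}$ up to a unit. Thus $\omega y$ corresponds to a unit multiple of $y$ on the summand $M\otimes(\mathbb S^{-1})^{\otimes d}$. Projecting to that summand shows that $y$ is in the image of $M\otimes(\Sigma r_1)^{\otimes d}$. By Lemma 4.3, it is a $d$-fold circle transfer. ∎

**Remark 4.4.** The map $t$ is zero on $\mathrm{MU}$-homology, since $T$ has only odd cells. A $d$-fold circle transfer therefore has Adams–Novikov filtration at least $d$. In particular, if $M$ is an $\mathrm{MU}$-module, no nonzero class $\omega y$ lifts in Construction 4.2.

## 5. Telescopes and algebraic $K$-theory

We finish by applying Theorem C to two sources of towers.

### 5.1. The cyclotomic tower

**Recollection 5.1.** Carmeli, Schlank and Yanovski construct a $\mathbb Z_p^\times$-pro-Galois extension of the $T(n)$-local sphere [CSY]. Taking fixed points for the torsion subgroup gives compatible $\mathbb Z/p^k$-Galois extensions $R_k$ of $R_0=L_{T(n)}\mathbb S$. Let $R_\infty$ be their $T(n)$-local colimit. By [BCSY, Proposition 6.19], the cyclotomic completion of a $T(n)$-local spectrum $M$ is
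$$M^{\wedge}_{\mathrm{cyc}}=L_{T(n)}\big(M\otimes R_\infty^{h\mathbb Z}\big),$$
and $K(n)$-local spectra are cyclotomically complete.

We define $\zeta_n$ to be the image of $1$ under $\Sigma^{-1}R_\infty\to R_\infty^{h\mathbb Z}$, and use the same name for its image in $\pi_{-1}L_{K(n)}\mathbb S$. In the descent spectral sequence, it is detected by the character $\mathbb G_n\to\mathbb Z_p$ classifying the extension, as in [DH, §8]. By [CSY, Theorem 5.8], this character restricts on $\mathcal O_D^\times\subset\mathbb G_n$ to the determinant followed by the projection $\mathbb Z_p^\times\to\mathbb Z_p$.

*Proof of Theorem A.* Put $X_k=M\otimes R_k$. By Recollection 4.1,
$$(M\otimes R_{k+1})^{hC_p}\simeq M\otimes(R_{k+1})_{hC_p}\simeq M\otimes R_k,$$
so this is a $\mathbb Z_p$-tower. Since $M$ is telescopic, tensoring with it inverts $T(n)$-equivalences and produces $T(n)$-local spectra. Hence $\widehat X\simeq M^{\wedge}_{\mathrm{cyc}}$.

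A power of $p$ annihilates $M$, so Theorem C applies to every class in $\pi_*(T\otimes\widehat X)$. Finally, if $u=t(\tilde u)\in\pi_*\mathbb S$ and $x\in\pi_*\widehat X$, then $ux=t(\tilde u\otimes x)$ is a circle transfer. ∎

*Proof of Corollary B.* The class $\zeta_ny$ is defined in $(v^{-1}F)^{\wedge}_{\mathrm{cyc}}$. By Theorem A, $u\zeta_ny$ lifts to $v^{-1}\pi_*F$, which proves the first claim.

For the second claim, $v$ acts invertibly on $L_{K(n)}F$, so it suffices to show that $\alpha_1\zeta_ny\ne0$. Let $E$ be Lubin–Tate theory, and consider the spectral sequence
$$H^s(\mathbb G_n;E_jF)\Longrightarrow\pi_{j-s}L_{K(n)}F.$$
The module $E_*F$ is even and maps onto $E_*/I_n$, with $y$ mapping to $1$.

Choose a uniformizer $\Pi\in\mathcal O_D$ with $\Pi^n=p$. The commuting elements $1+\Pi$ and $1+p$ define a homomorphism $\mathbb Z^2\to\mathcal O_D^\times$, and they act trivially on $E_*/I_n$. We restrict our classes along this homomorphism.

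The class $\alpha_1$ is detected by the cocycle $t_1$. Modulo $I_n$, this is nonzero on $1+\Pi$, and it vanishes on $1+p$ because $n\ge2$. The character detecting $\zeta_n$ takes a unit value on $1+p$, because $\det(1+p)=(1+p)^n$ and $p\nmid n$. Their cup product is therefore nonzero in $H^2(\mathbb Z^2;E_*/I_n)$.

It follows that the product is nonzero in $H^2(\mathbb G_n;E_{2p-2}F)$. The only differential that could hit it starts in $H^0(\mathbb G_n;E_{2p-3}F)=0$. ∎

### 5.2. Algebraic $K$-theory

Ausoni and Rognes predicted that telescopically localized algebraic $K$-theory satisfies Galois descent [AR]. This holds for finite $p$-groups [CMNN] and fails for $\mathbb Z_p$ [BHLS]. The following part of the prediction survives.

**Corollary 5.2.** *Let $A_0\to A_1\to\cdots$ be a compatible system of $T(n)$-local $\Gamma_k$-Galois extensions $A_k$ of $A_0$, and let $T(n+1)$ be the telescope of a finite type $n+1$ spectrum. Then the image of*
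$$T(n+1)_*K(A_0)\longrightarrow T(n+1)_*\big(\operatorname{colim}_kK(A_k)\big)^{h\mathbb Z^d}$$
*contains every $d$-fold circle transfer.*

*Proof.* By [CMNN], $L_{T(n+1)}K$ satisfies descent along $T(n)$-local Galois extensions whose group is a finite $p$-group. The spectra $T(n+1)\otimes K(A_k)$ therefore form a $\mathbb Z_p^d$-tower. A power of $p$ annihilates $T(n+1)$, so Theorem C applies. ∎

**Example 5.3.** Let $p\ge7$, let $L$ be the periodic Adams summand, and let $M=v_2^{-1}\mathbb S/(p,v_1)\otimes K(L^{hp^k\mathbb Z})$ with $k\gg0$. By [BHLS, §7], the cyclotomic completion of $M$ is its $K(2)$-localization, and the map $\pi_*M\to\pi_*L_{K(2)}M$ is not surjective. Here Theorem A applies to the telescope map itself, and shows that its nonzero cokernel is annihilated by every circle transfer.

## References

[AR] C. Ausoni and J. Rognes, *Algebraic K-theory of topological K-theory*, Acta Math. 188 (2002).

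[BCSY] T. Barthel, S. Carmeli, T. Schlank and L. Yanovski, *The chromatic Fourier transform*, Forum Math. Pi 12 (2024).

[BHLS] R. Burklund, J. Hahn, I. Levy and T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.

[BMQ] M. Behrens, M. Mahowald and J. D. Quigley, *The 2-primary Hurewicz image of tmf*, Geom. Topol. 27 (2023).

[CD] C. Carrick and J. M. Davies, *On periodic families in the stable stems of height two*, preprint (2025).

[CM] D. Clausen and A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).

[CMNN] D. Clausen, A. Mathew, N. Naumann and J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions on ring spectra*, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[CSY] S. Carmeli, T. Schlank and L. Yanovski, *Chromatic cyclotomic extensions*, Geom. Topol. 28 (2024).

[DH] E. Devinatz and M. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology 43 (2004).

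[Kn] K. Knapp, *Some applications of K-theory to framed bordism: e-invariant and transfer*, Habilitationsschrift, Bonn (1979).

[KP] D. Kahn and S. Priddy, *Applications of the transfer to stable homotopy theory*, Bull. Amer. Math. Soc. 78 (1972).

[Ku] N. Kuhn, *Tate cohomology and periodic localization of polynomial functors*, Invent. Math. 157 (2004).

[Mah] M. Mahowald, *bo-resolutions*, Pacific J. Math. 92 (1981).

[Mil] H. Miller, *On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space*, J. Pure Appl. Algebra 20 (1981).

[MRS] M. Mahowald, D. Ravenel and P. Shick, *The triple loop space approach to the telescope conjecture*, Contemp. Math. 271 (2001).

[Rav] D. Ravenel, *Localization with respect to certain periodic homology theories*, Amer. J. Math. 106 (1984).
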